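\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ind}{ind}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Fp}{\overline{\mathbf{F}}_p}

\title{Which Alternating Groups are Quotients of a Fuchsian Group?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$ beyond an absolute constant, we determine exactly which Fuchsian groups map onto the alternating group $A_n$. Apart from degenerate signatures and three explicit families, the only obstruction is the Riemann--Hurwitz inequality. This is the sharp and uniform form of Higman's conjecture.
\end{abstract}

\section{Introduction}

In 1901 Miller \cite{Miller} found out which alternating groups are quotients of the modular group. Higman later conjectured that every Fuchsian group, always taken finitely generated and non-elementary, maps onto $A_n$ for all large $n$. After work of Conder \cite{Conder80,Conder81} and others, the conjecture was proved by Everitt \cite{Everitt} using coset diagrams. Liebeck and Shalev \cite{LS} gave a second proof using characters.

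These theorems fix the group and let $n$ tend to infinity. They do not answer Miller's question for the group, namely \emph{which} $A_n$ occur, and they are silent when the periods are comparable with $n$. For the triangle groups with two periods fixed, Everitt's method gives a threshold quadratic in the third. A linear threshold was conjectured in \cite{linear}, and proved there when one period is $3$. We answer Miller's question for all Fuchsian groups at once, leaving out a finite set of degrees that does not depend on the group.

Let $\Gamma$ have signature $(h;m_1,\dots,m_r)$, where parabolic and boundary generators have period $m_i=\infty$. The \emph{index} $\ind x$ of $x\in S_n$ is $n$ minus its number of cycles, fixed points included. Let $\cA_i$ be the set of elements of $A_n$ of order dividing $m_i$, every integer being a divisor of $\infty$. Put
\[
v_i=\max\{\ind x:x\in\cA_i\},\qquad \bar m_i=\operatorname{lcm}\{\text{order of }x:x\in\cA_i\}.
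\]
Call $x\in\cA_i$ \emph{extremal} if $\ind x=v_i$. The $\bar m_i$ greater than $1$ are the \emph{reduced periods}, and their order is immaterial.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. For $n\ge n_0$, a Fuchsian group $\Gamma$ maps onto $A_n$ if and only if
\begin{equation}\label{hyp}
2h-2+\sum_i(1-1/\bar m_i)>0
\end{equation}
and, when $h=0$, we have
\begin{equation}\label{RH}
\sum_i v_i\ge 2n-2
\end{equation}
and none of the following holds:
\begin{enumerate}
\item[(a)] there is equality in \eqref{RH}, and for $q=2$ or $q=3$ there are two values of $i$ for which every extremal element has all its cycle lengths divisible by $q$;
\item[(b)] there is equality in \eqref{RH}, the reduced periods are $(2,3,\bar m)$, $3$ divides $n$, and extremal elements for $2$ and $\bar m$ never have more than two cycles of odd length between them;
\item[(c)] $n=2d-2$ with $d$ prime, and the reduced periods are $(2,2,2,d)$ or $(2,3,3d)$.
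\end{enumerate}
\end{theorem}

Each exception occurs infinitely often. For example, take $d$ prime and $n=3(d+1)/2$. Then $(3,3,d)$ falls under (a), and $(2,3,2d)$ falls under (b) if $d\equiv5\pmod 8$.

When $h=0$ we prove the same for symmetric groups. Prescribe signs $\varepsilon_i$ with product $1$, and let $\cA_i$ consist of the permutations of sign $\varepsilon_i$ and order dividing $m_i$, assumed to exist. Then the criterion of Theorem \ref{main} decides whether there is a homomorphism $\Gamma\to S_n$ with these signs whose image contains $A_n$. Here (c) applies only if all the signs are $+1$.

For triangle groups, which are the heart of Higman's conjecture, we obtain the following. The second part proves the conjecture of \cite{linear}.

\begin{corollary}\label{cor}
Let $n\ge n_0$, and let $\Gamma$ be the triangle group $(m_1,m_2,m_3)$, with finite periods and $\mu=1-\sum 1/m_i>0$.
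\begin{enumerate}
\item Suppose the $m_i$ are primes not exceeding $n$, so that $v_i=(m_i-1)\lfloor n/m_i\rfloor$ for odd $m_i$ and $v_i=2\lfloor n/4\rfloor$ for $m_i=2$. Then $\Gamma$ maps onto $A_n$ if and only if $v_1+v_2+v_3\ge2n-2$, except that $(3,3,d)$ does not map onto $A_{3(d+1)/2}$.
\item For any periods, $\Gamma$ maps onto $A_n$ if $n\ge 2(m_1+m_2+m_3)/\mu$.
\end{enumerate}
\end{corollary}

One reason for studying these quotients is that those with torsion-free kernel correspond to group actions on Riemann surfaces. For these we have:

\begin{theorem}\label{smooth}
Let $\Gamma$ be cocompact, let $n\ge n_0$, and suppose that $A_n$ has elements $x_i$ of order exactly $m_i$. If $h=0$, suppose that $\sum\ind x_i\ge 2n$, and exclude the periods $(2,2,2,d)$ with $d$ prime and $n=2d-2$. Then $\Gamma$ maps onto $A_n$ with torsion-free kernel.
\end{theorem}

When $h=0$ such a map requires elements with $\sum\ind x_i\ge2n-2$, and this sum is even. So only the case of equality is left open for torsion-free kernels. We have not computed $n_0$.

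In the critical range the covers that we need have genus $0$ or $1$, and we know of no way to draw coset diagrams for them all. Instead we choose a prime $p$ between $n/2$ and $n$, and build the cover $p$-adically. It is assembled from a lift of Frobenius, of degree $p$, and an elementary cover of degree $n-p$. The prime cycle needed for Jordan's theorem then comes for free.

This method owes much to earlier work. The shape of the reduction, an inseparable centre with tails attached, is that of Wewers \cite{Wewers}. Song, Wen and Zhang \cite{SWZ} used it, with a lemma of Henrio \cite{Henrio}, to solve the Hurwitz existence problem in prime degree. Our way of gluing is that of Brezner and Temkin \cite{BT}. What is added here is the auxiliary cover, which frees the degree from being prime, together with a count of what it costs in genus.

Section \ref{plan} proves that the conditions are necessary and states the existence result behind their sufficiency. That result is proved in Section \ref{patch}, and the theorems are deduced in Section \ref{proof}.

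\section{The plan}\label{plan}

We identify cycle types with partitions of $n$. A \emph{datum} of genus $g$ is a list $\lambda=(\lambda_1,\dots,\lambda_r)$ of types with
\[
\sum\ind\lambda_i=2n-2+2g,\qquad g\in\mathbf Z,\ g\ge0 .
\]
It is \emph{realizable} if there are permutations of these types, with product $1$, generating a transitive group. By Riemann's existence theorem, this says that some connected cover of the sphere has these local degrees over its branch points. The cover then has genus $g$. The datum is \emph{full} if the group can be chosen to contain $A_n$. Neither property depends on the order of the list.

We quote three results.
\begin{enumerate}
\item[(J)] A transitive subgroup of $S_n$ that contains a cycle of prime length $p$, with $n/2<p\le n-3$, contains $A_n$. (It is primitive, so Jordan's theorem \cite[Theorem 13.9]{Wielandt} applies.)
\item[(E)] A datum containing the type $(n)$ is realizable \cite[Proposition 5.2]{EKS}.
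\item[(B)] A datum $((d,1^{n-d}),\alpha,\beta)$ of genus $0$ is realizable if the parts of $\alpha$ and $\beta$, taken together, have greatest common divisor $1$ (\cite{Boccara}; see also \cite{Zannier}).
\end{enumerate}

\begin{lemma}[see \cite{EKS}]\label{merge}
Given types $\alpha,\beta$, there are permutations of these types whose product has index $\ind\alpha+\ind\beta$ if this sum is at most $n-1$, and index at least $n-2$ otherwise.
\end{lemma}

\begin{proof}
Add to $(\alpha,\beta,(n))$ the fewest transpositions that make it a datum, and apply (E). The number added is $n-1-\ind\alpha-\ind\beta$ in the first case, and at most one in the second.
\end{proof}

To \emph{merge} $\alpha$ and $\beta$ is to replace them by the type of this product. If the merged list is a realizable or full datum, so is the original.

\begin{lemma}
The conditions of Theorem \ref{main}, and of its version with signs, are necessary.
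\end{lemma}

\begin{proof}
A homomorphism to $S_n$ with the given signs factors through the group with the reduced periods. If \eqref{hyp} fails, that group is soluble or is $A_5$.

Now let $h=0$. A homomorphism with image containing $A_n$ gives a connected cover $f:C\to\PP$, so \eqref{RH} holds. Let $F$ be the fundamental group of the punctured sphere, and $H$ the stabilizer of a sheet. By primitivity, $H$ is maximal in $F$. If there is equality in \eqref{RH}, then $C$ is a sphere and the generators have extremal images.

In case (a), put the two branch points at $0$ and $\infty$. Then $f$ is the $q$th power of a rational function, which contradicts primitivity.

In case (b), map $F$ onto $S_3$ so that the three loops have orders $2,3,2$. The group $H$ is generated by loops, with product $1$, about the punctures of $C$. All of them die in $S_3$ except at most two, which become involutions. So the image of $H$ has order at most $2$, and $H$ lies in a subgroup of index $3$, a contradiction.

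In case (c) it is enough to treat $(2,2,2,d)$, which is a normal subgroup of index $3$ in $(2,3,3d)$. The last generator must map to a $d$-cycle, whose index $n/2$ is even. The three involutions have even indices, at most $n/2$. So either $C$ is a sphere and two involutions have no fixed points, which is excluded as in (a), or $C$ is a torus and none of the three has a fixed point.

In the latter case, send the first three loops to the three involutions of a four-group $W\subset SO(3)$, and the fourth loop to $1$. The restriction to $H$ factors through $\pi_1(C)$, and it is onto because $H$ is maximal. Hence $f$ lifts to a $W$-equivariant map $\tilde C\to S^2$ of degree $n$, where $\tilde C$ is an unramified $W$-cover of $C$. This map is a section of the flat bundle $(\tilde C\times S^2)/W$. Along it the vertical tangent bundle has degree $2n/4$, which is even. So the flat $SO(3)$-bundle has $w_2=0$. But the holonomies of the two generators of $\pi_1(C)$ have anticommuting lifts to $SU(2)$, so $w_2\ne0$.
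\end{proof}

For the converse we need a supply of full data. A \emph{piece} is a connected cover of the sphere, unbranched outside $0,1,\infty$, in which some points of these three fibres are \emph{marked}. We write it as $(\mu_1\mid\mu_2\mid\mu_3)$, listing the local degrees and starring the marked ones. A piece of genus $\gamma$ with $M$ marks has \emph{cost}
\[
\gamma+\max(M-1,0).
\]
A \emph{sketch} for $(\lambda_1,\lambda_2,\lambda_3)$ is a finite collection of pieces such that, for each $i$, the unmarked parts in the $i$th fibres together form a submultiset of $\lambda_i$. The marked parts are unrestricted. The degree and cost of a sketch are the sums of those of its pieces.

\begin{proposition}\label{key}
Let $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ be a datum of degree $n$ and genus $g$, and let $p$ be a prime with $n/2<p\le n-3$. If $\lambda$ has a sketch of degree $n-p$ and cost at most $g$, then $\lambda$ is full.
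\end{proposition}

\section{Patching}\label{patch}

This section proves Proposition \ref{key}. Note that $p\ge5$.

\subsection*{Preparing the sketch}

\begin{lemma}\label{tidy}
There is a cover $Y\to\PP$ of degree $n-p$, perhaps disconnected, with $M$ marked points over $0,1,\infty$, and with \emph{selected} points of local degrees $e_1,\dots,e_l$ over $l$ distinct further points, such that:
\begin{enumerate}
\item the unmarked local degrees in the $i$th fibre form a submultiset of $\lambda_i$, with complement $\nu_i$ say;
\item no non-empty set of marked points in the $i$th fibre has the same total degree as a submultiset of $\nu_i$;
\item outside the three fibres only selected points ramify, and each component contains a marked or a selected point;
\item $\sum(e_j+1)=2g+\chi-2M$, where $\chi$ is the number of points in the three fibres minus $n-p$.
\end{enumerate}
\end{lemma}

\begin{proof}
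We work with tuples in $S_{n-p}$ having product $1$. A tuple consists of $a_1,a_2,a_3$ in this order, with $M$ of their cycles marked, together with $k$ transpositions placed anywhere among them, and a last entry $\sigma$. We also carry a set $Z$ of points containing the support of $\sigma$. We require that every orbit of the tuple meets $Z$ or contains a marked cycle, and that each of the $k$ transpositions is supported in an orbit meeting $Z$. Put
\[
E=2M-\chi+k+|Z|+(\text{number of cycles of $\sigma$ on $Z$}),
\]
with $\chi$ computed from the cycles of the $a_i$.

Start with the monodromy of the sketch, with $k=0$ and $\sigma=1$, and let $Z$ contain one sheet from each unmarked piece. A piece of genus $\gamma$ contributes $2-2\gamma$ to $\chi$. So $E$ is twice the cost, and $E\le2g$. We modify the tuple without increasing $E$.

Suppose first that $j\ge1$ marked cycles of $a_i$ have the same total length as $j'$ unused parts of $\lambda_i$. Join these cycles into one, and cut it into unmarked cycles of those $j'$ lengths. This writes $a_i$ as a new $a_i$ times $j+j'-2$ transpositions, which we insert in the tuple. The points involved now lie in one orbit. Add one of them to $Z$. The change in $E$ is at most
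\[
-2j-(j'-j)+(j+j'-2)+2=0 .
\]
As $M$ decreases, after finitely many steps condition 2 holds.

Next we remove the transpositions. Let $\tau$ be one of them, and consider the graph joining each point to its images under the entries other than $\tau$ and $\sigma$. In this graph the support of $\tau$ is at finite distance from $Z$.

We can slide $\tau$ past a neighbouring entry other than $\sigma$, conjugating that entry by $\tau$ and carrying its marks along. This only moves ends of edges between the two points of the support of $\tau$, so the distance is unchanged. If the distance is positive, a shortest path starts with an edge belonging to some entry $b$. Slide $\tau$ to the appropriate side of $b$, and apply one of
\[
(\tau,b)\mapsto(b,b^{-1}\tau b),\qquad (b,\tau)\mapsto(b\tau b^{-1},b).
\]
This leaves the graph alone and moves the support one step along the path.

We may therefore assume that the support of $\tau$ meets $Z$. Slide $\tau$ next to $\sigma$, replace the pair by $\tau\sigma$, and add the support of $\tau$ to $Z$. Either $Z$ gains a point and the number of cycles on it is unchanged, or $Z$ is unchanged and that number changes by one. Since $k$ drops by one, $E$ does not increase. If an orbit splits, both halves meet the support of $\tau$, and hence $Z$. So our requirements persist.

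When $k=0$, let $Y$ have monodromy $a_1,a_2,a_3$ followed by the cycles of $\sigma$ on $Z$, each over a point of its own. Select the points corresponding to these cycles. The inequality $E\le2g$ reads $\sum(e_j+1)\le2g+\chi-2M$. The two sides have the same parity by the Riemann--Hurwitz formula. Selecting more unramified points, over new points of $\PP$, gives equality.
\end{proof}

Let $N_i$ be the number of parts of $\nu_i$ plus the number of marks in the $i$th fibre. Put $d_j=e_j+1$ and $D=\sum d_j$. The $\lambda_i$ have $n+2-2g$ parts in all, so condition 4 gives $N_1+N_2+N_3=p+2-D$. Thus the integers $b_i=p-N_i$ satisfy
\begin{equation}\label{bs}
b_1+b_2+b_3=2p-2+D,\qquad D\le b_i\le p-1 .
\end{equation}

\subsection*{Collars and tails}

We work over $K=\mathbf C_p$, which is isomorphic to $\mathbf C$ as a field. Choose radii $\rho_1<\rho_2<1$ in $|K^\times|$, with $\rho_1^{2p}>|p|$. Later we take $\rho_1$ closer still to $1$. Put
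\[
A=\{\rho_1\le|t|\le\rho_2\},\qquad B=\{\rho_1^p\le|s|\le\rho_2^p\},\qquad \Delta=\{|s|\le\rho_2^p\}.
\]
For analytic functions on an annulus, write $F\preceq G$ if $|F|_\rho\le|G|_\rho$ for the Gauss norm at every radius $\rho$ of the annulus. Write $F\prec G$ if the inequality is always strict, and $F\sim G$ if $F-G\prec G$.

A function $\beta\sim s$ is an automorphism of $B$. If $p\nmid u$, then $\beta/s$ has a $u$th root. Hence $\beta$ lifts to the \emph{Kummer cover} $\xi^u=s$ of $B$.

Let $-p<e\le p$ and $e\ne0$. A \emph{collar of type $e$} is a map $f:A\to B$ with $f\sim t^p$ and $f'\sim pt^{e-1}$. The next lemma is a case of a theorem of Brezner and Temkin \cite{BT}. We give a direct proof.

\begin{lemma}\label{collar}
If $f$ and $f_0$ are collars of the same type, there are automorphisms $\alpha\sim t$ of $A$ and $\beta\sim s$ of $B$ with $\beta\circ f=f_0\circ\alpha$.
\end{lemma}

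\begin{proof}
We may take $f_0=t^p+(p/e)t^e$ if $e<p$, and $f_0=t^p$ if $e=p$. Put $\theta=pt^e$, so that $\theta\prec t^p$. Let $\mathcal H$ be the closed space of functions on $A$ involving only exponents prime to $p$. If $\psi$ is analytic on $B$, $F\sim t^p$ and $\delta\prec t^p$, then termwise expansion gives
\begin{equation}\label{taylor}
\psi(F+\delta)-\psi(F)\preceq\psi(F)\,\delta/t^p .
\end{equation}

Write $f=\gamma(t^p)+H$ with $H\in\mathcal H$. Then $\gamma\sim s$, and the hypothesis on $f'$ gives $H-(f_0-t^p)\prec\theta$. Replace $f$ by $\gamma^{-1}\circ f$. By \eqref{taylor}, applied to $\psi=\gamma^{-1}-s$, we now have $f-f_0\prec\theta$.

By \eqref{taylor} again, the operator $\psi(t^p)+H\mapsto\psi(f)+H$ differs from the identity by an operator of norm less than $1$, uniformly in the radius. So every function on $A$ is uniquely $\psi(f)+H$ with $H\in\mathcal H$, and the projection $\pi$ to $\mathcal H$ increases no Gauss norm. Moreover
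\begin{equation}\label{proj}
\pi(\psi(t^p))=\pi(\psi(t^p)-\psi(f))\preceq\psi(t^p)\,\theta/t^p .
\end{equation}

Define $\Phi(w)=\theta^{-1}\pi(f_0(t+tw))$ for $w\in\theta^{-1}\mathcal H$ with $\|w\|\le\epsilon$, where $\|\cdot\|$ is the supremum norm. As $\Phi(0)=\theta^{-1}\pi(f_0-f)$, we can choose $\epsilon<1$ with $\|\Phi(0)\|\le\epsilon$. If $w_1-w_2=\delta$, the binomial theorem gives
\[
f_0(t+tw_1)-f_0(t+tw_2)=t^p\delta^p+\theta\delta+\theta R,\qquad \|R\|\le\max(\epsilon,\rho_2)\|\delta\| .
\]
Here $\pi(\theta\delta)=\theta\delta$. Also $t^p\delta^p$ is a series in $t^p$ plus an error $\preceq pt^p\delta^p$, so $\pi(t^p\delta^p)\preceq\theta\delta^p$ by \eqref{proj}. Therefore $w\mapsto w-\Phi(w)$ is a contraction of the ball into itself. At its fixed point $\Phi(w)=0$, that is, $f_0(t+tw)=\beta(f)$ for some $\beta$. Since $f_0(t+tw)\sim f$, we have $\beta\sim s$.
\end{proof}

The covers in the next lemma are the \emph{tails}. The choice of the points $y_j$ in its proof is a special case of Henrio's lemma \cite{Henrio}, as used in \cite{SWZ}.

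\begin{lemma}\label{tails}
\begin{enumerate}
\item Let $\alpha_1,\dots,\alpha_N$, with $N\le p$, be integers with sum $p$ and with no proper non-empty subsum divisible by $p$. There is a connected finite cover of $\Delta$, unbranched outside $0$, whose local degrees over $0$ are the positive $\alpha_j$. Over $B$ it is the disjoint union of a collar of type $p-N+1$ and a Kummer cover of degree $-\alpha_j$ for each negative $\alpha_j$.
\item For $1\le e<p$ there is a connected finite \'etale cover of $\Delta$ which over $B$ is the disjoint union of a collar of type $-e$ and a Kummer cover of degree $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $N=1$ use $t^p$. Otherwise put $y_N=0$. The $N-2$ homogeneous equations
\[
\sum_j\alpha_jy_j^k=0,\qquad 1\le k\le N-2,
\]
in the other $N-1$ unknowns have a non-zero solution over $\Fp$. The equation with $k=0$ holds too. If the $y_j$ took fewer than $N$ values, then by Vandermonde's determinant the $\alpha_j$ belonging to each value would have sum divisible by $p$. There are at least two values, so this is impossible. The $y_j$ are thus distinct, and expansion at infinity shows that
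\[
\sum_j\frac{\alpha_j}{X-y_j}=\frac{c}{\prod_j(X-y_j)},\qquad c\neq0 .
\]

Lift $c$ and the $y_j$ to the Witt vectors of $\Fp$, and put $f=\prod(X-y_j)^{\alpha_j}$. Then
\[
f'/f=(c+pR(X))\Big/\prod_j(X-y_j),
\]
where $R$ is an integral polynomial of degree at most $N-1$. Choose $\kappa$ with $c\kappa^{N-1}=p$. On the disc $|X|<|\kappa|^{-1}$, the function $f$ is unramified away from its zeros and poles. Where also $|X|>1$, the dominant terms of $f$ and $f'$ are $X^p$ and $cX^{p-N}$. In the coordinates $t=\kappa X$ and $s=\kappa^pf$ we therefore have a collar of type $p-N+1$.

The preimage of $\Delta$ is the disc $|t|\le\rho_2$ with a small open disc removed about each pole. It is connected. On the residue disc of a pole $y_j$, the function $f$ is $(X-y_j)^{\alpha_j}$ times a unit, and this unit has a root of order $-\alpha_j$. So the other components over $B$ are the stated Kummer covers.

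(2) Argue in the same way with $f=X^p+X^{-e}$ and $-e\kappa^{p+e}=p$. The zeros of $f'=X^{-e-1}(pX^{p+e}-e)$ all have $|X|=|\kappa|^{-1}$.
\end{proof}

\subsection*{The centre}

\begin{lemma}\label{centre}
Let $d_j\ge2$ and $b_1,b_2,b_3$ satisfy \eqref{bs}. There are distinct $z_1,\dots,z_l\in\Fp\setminus\{0,1\}$, a constant $c\ne0$, and a rational function $G$ with poles only at the $z_j$ and $\infty$, such that
\[
x^{b_1}(x-1)^{b_2}\prod_j(x-z_j)^{-d_j}=c\,(x^{p-1}+G') .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the left side times $dx$. We first arrange that its residues vanish in characteristic $0$.

Join a black and a white vertex on the sphere by $l+1$ edges. Attach $b_1-l$ leaves to the first vertex and $b_2-l$ to the second. Put $d_j-2$ of the leaves in the $j$th face, and the remaining $b_1+b_2-D$ in the last face. Take the Belyi function of this dessin, with the two vertices at $0,1$ and the last face at $\infty$. It has local degrees $b_1+1$ and $b_2+1$ at $0$ and $1$, and poles of orders $d_j-1$ at points $z_j\in K$. Its differential is a multiple of $\eta$, which therefore has no residues.

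We claim that $0,1,\infty$ and the $z_j$ have distinct reductions. Suppose that some residue class contains two or more of them. Choose a coordinate $y$, affine in $x$ or in $1/x$, in which the smallest closed disc in the class containing these points is $|y|\le1$. If one of $0,1,\infty$ is in the class, put it at $y=0$. Rescale $\eta$ and reduce it. The reduced form has no residues, since each of its residues is the reduction of a sum of residues. If the class is that of $\infty$, where $\eta$ has order $b_3-2p$, multiply by $y^{2p}$; this does not create residues. We obtain a form without residues,
\[
y^a\prod_{j=1}^k(y-y_j)^{-\delta_j}\,dy,\qquad \delta=\sum\delta_j\le D,
\]
with distinct $y_j$. By \eqref{bs} there are two possibilities.
\begin{itemize}
\item The class contains one of $0,1,\infty$. Then $k\ge1$, the $y_j$ are non-zero, and $\delta\le a\le p-1$. Partial fractions give a primitive of degree $a+1-k<p$. It has local degree $a+1$ at $0$, which is absurd.
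\item The class contains none of them. Then $a=0$ and $k\ge2$. There is a primitive of degree $\delta-k<p$ with local degree $\delta-1$ at $\infty$, again absurd.
\end{itemize}
This proves the claim, and we may now regard $\eta$ as a form over $\Fp$.

The polynomial part of $\eta$ has degree $2p-2-b_3$, and its finite poles have order less than $p$ and no residue. So only the term $cx^{p-1}dx$ can fail to be exact, and it remains to show that $c\ne0$. Suppose $c=0$. Then $b_3\le p-2$ and $\eta=dH$, where $H$ has a pole of order $2p-1-b_3>p$ at $\infty$ and has degree
\[
(2p-1-b_3)+(D-l)=b_1+b_2+1-l .
\]
Subtracting a combination of $1$ and $x^p$, we can make $H(0)=H(1)=0$ without changing the degree. The order of $H$ at $0$ is $b_1+1$ or a positive multiple of $p$, and so is at least $b_1+1$. Likewise its order at $1$ is at least $b_2+1$. This is too many zeros.
\end{proof}

\subsection*{Gluing}

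\begin{proof}[Proof of Proposition \ref{key}]
Take $Y$ from Lemma \ref{tidy}, and $z_j,G$ from Lemma \ref{centre}. Lift the $z_j$ and the partial fraction coefficients of $G$ to $K$, and put
\[
\phi=x^p+pG(x).
\]
Call $0,1,\infty$ and the $z_j$ \emph{special}. At a finite special point $\xi$ use the coordinate $t=x-\xi$ on the source, and on the target the coordinate $s$ obtained by subtracting $\xi^p$. At $\infty$ use reciprocals on both, so that $ds/dt=x^2\phi'/\phi^2$ there.

The reduction of $\phi$ is $x^p$, and Lemma \ref{centre} gives the reduction of $\phi'/p$. So if $\rho_1$ is close enough to $1$, then on the annulus $A$ at each special point we have $s\sim t^p$ and $ds/dt\sim cpt^{e-1}$ with $|c|=1$. Here
\[
e=b_i+1=p-N_i+1\ \text{ at }0,1,\infty,\qquad e=1-d_j=-e_j\ \text{ at }z_j .
\]
If $e\ne p$ we can make $c=1$ by multiplying $t$ by a unit and $s$ by its $p$th power. If $e=p$, then $c$ reduces to $1$ automatically. Thus $\phi$ gives a collar of type $e$.

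Remove the discs $|t|<\rho_1$ from the source to obtain $U$, and the discs $|s|<\rho_1^p$ from the target to obtain $V$. For $\rho_1$ close to $1$, the relation $|s|=|t|^p$ holds from slightly below $|t|=\rho_1$ up to $|t|=1$, and $\phi'$ has no zero on $U$. So $U$ is a connected component of $\phi^{-1}(V)$. The map $U\to V$ is finite \'etale of degree $p$, and over each annulus $B$ it is the collar just found.

By Riemann's existence theorem we may take $Y$ to be defined over $K$, with its $j$th selected point over $z_j^p$. Its degree is less than $p$, so its monodromy group has order prime to $p$. A connected finite \'etale cover of an annulus or punctured disc with such a monodromy group is a Kummer cover \cite[\S6.3]{Berkovich}. Hence over each special disc $\Delta$ of the target, $Y$ is a disjoint union of discs $\xi^u=s$, one for each point of the fibre over the centre.

We replace some of these discs by tails. Over $z_j^p$, replace the disc of the selected point by the tail of Lemma \ref{tails}(2) with $e=e_j$. Over the $i$th of $0,1,\infty$, replace the discs of all the marked points by a single tail from Lemma \ref{tails}(1). For the integers $\alpha_j$ take the parts of $\nu_i$ and the negatives of the marked degrees. There are $N_i\le p$ of them, and their sum is $p$. The marked degrees total less than $p$, so a subsum divisible by $p$ equals $0$ or $p$. If it were proper and non-empty, then it or its complement would violate condition 2 of Lemma \ref{tidy}. So the tail exists.

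We now have the cover $U\sqcup Y|_V$ of $V$, and a cover of degree $n$ of each disc $\Delta$. Over the annulus $B$, both consist of one collar and some Kummer covers, with the same type and the same degrees. Glue $\Delta$ to $V$ along $B$ by the automorphism $\beta$ of Lemma \ref{collar}. Upstairs, glue the collars by $\alpha$ and the Kummer covers by lifts of $\beta$.

The result is a finite map $C\to X$ of smooth rigid curves. As $\beta\sim s$, the curve $X$ has a formal model whose special fibre is a projective line with one more projective line attached at each special point. So $X$ is proper of genus $0$. By rigid GAGA \cite{FvdP}, $C\to X$ is an algebraic cover of $\PP$, of degree $n$. It is branched only over the centres of three of the discs, with local degrees $\lambda_1,\lambda_2,\lambda_3$.

The curve $C$ is connected. Indeed $U$ and the tails are connected, every tail meets $U$, every component of $Y|_V$ meets a tail by condition 3 of Lemma \ref{tidy}, and each remaining disc meets $Y|_V$.

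Finally, the Gauss point of $U$ has degree $p$ over the Gauss point of $V$, because $\phi$ reduces to $x^p$. A local degree divides the degree of the Galois closure, so $p$ divides the order of the monodromy group. As $n<2p$, an element of order $p$ is a $p$-cycle, and (J) finishes the proof.
\end{proof}

\section{The proof of the theorem}\label{proof}

We prove together the sufficiency in Theorem \ref{main}, with signs if $h=0$, and Theorem \ref{smooth}. For the latter, which we call the \emph{exact setting}, let $\cA_i$ be the set of elements of $A_n$ of order exactly $m_i$. Generators for which $\cA_i=\{1\}$ are discarded.

Suppose there is a sequence of counterexamples with $n\to\infty$. We pass to subsequences freely, and all asymptotic notation refers to the sequence. The first task is to describe the extremal elements. For a fixed $i$, drop the subscript and let the \emph{weight} $w$ be the limit of $(n-v)/n$. Call the generator \emph{thin} if $w=0$.

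\begin{lemma}\label{shape}
If a generator is not thin, there is a fixed integer $k$, its \emph{base}, such that each cycle length occurring in $\cA$ is either \emph{short}, dividing $k$, or \emph{long}, of the form $ed$ with $e\mid k$ and $d$ a prime of order of magnitude $n$. All but boundedly many cycles of an extremal element have length $k$. One of the following holds.
\begin{enumerate}
\item The generator is \emph{pure}: there are no long cycles, the reduced period is $k\ge2$, and $w=1/k$.
\item The generator is \emph{mixed}: every extremal element has a long cycle, its short cycles cover $(x+o(1))n$ points, and $w=x/k$. Every prime $d$ as above is at least $(x-o(1))n$. Hence $x\le1/(1+j)$, where $j$ is the sum of the factors $e$ over the long cycles. If $k=1$, the number of fixed points is less than every such $d$.
\end{enumerate}
In particular $w\le1/2$ for every generator.
\end{lemma}

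\begin{proof}
Suppose that $m$ has divisors $e\to\infty$ with $e=o(n)$. In an element of $\cA$, keep one cycle of each length, and one more cycle if this is needed to make the rest an even permutation. Replace the rest by an even number of $e$-cycles and fewer than $2e$ fixed points. The result lies in $\cA$ and has $o(n)$ cycles, so the generator is thin.

Otherwise, by a diagonal argument, we may assume that there are constants $k$ and $c>0$ such that $k\mid m$, and every divisor of $m$ divides $k$ or exceeds $cn$. A divisor of $m$ that does not divide $k$, and is minimal under divisibility with this property, is prime, since otherwise it would be at most $k^2$. This gives the possible lengths.

If $e$ is a proper divisor of $k$, we can replace $2k/e$ cycles of length $e$ by two of length $k$, staying in $\cA$. So an extremal element has boundedly many cycles of length other than $k$. It also follows that its short cycles cover as few points as possible, up to a bounded error. Thus it has a long cycle if any element of $\cA$ does.

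If the short cycles covered more than $d+O(1)$ points, we could replace an even number of $k$-cycles, keeping at least one, by a $d$-cycle and fewer than $2k$ fixed points. This would lower the number of cycles. When $k=1$, having $d$ fixed points is enough. Thus $d\ge(x-o(1))n$, and $1-x\ge jx$.
\end{proof}

\begin{lemma}\label{double}
Outside the exact setting, consider a mixed generator with $k=2$ and $x=1/3$. If an extremal element has two long cycles, then there is another with one long cycle, at least two fixed points, and the same number of cycles of odd length.
\end{lemma}

\begin{proof}
The two lengths are primes $s\le s'$, both $(1/3+o(1))n$. Let $f$ be the number of fixed points. Take instead one cycle of length $2s'$, together with transpositions and $f'\le3$ fixed points, with the correct sign. Then $f'\equiv f\pmod2$, and the number of cycles changes by
\[
-1-(s'-s)/2+(f'-f)/2 .
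\]
This cannot be negative, so $s'=s$ and $f'=f+2$.
\end{proof}

Proposition \ref{key} will be used through the next lemma.

\begin{lemma}\label{use}
Let $c>0$ be fixed. A datum $(\lambda_1,\lambda_2,\lambda_3)$ of genus $g$ and large degree $n$ is full in each of the following cases.
\begin{enumerate}
\item $g\ge cn$.
\item $g\ge1$ and $\lambda_1$ has at least $cn$ fixed points.
\item There is a sketch consisting of $\lfloor cn\rfloor$ copies of a piece $P$, of cost $0$ and fixed degree $L$, together with a possibly empty collection $S$ of pieces of cost $0$, whose total degree $s$ satisfies $s\le(1/2-c)n$ and $\gcd(n-s,L)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the prime number theorem there is a prime $p=n-u$ with $3\le u=o(n)$. In case 1 take the piece with monodromy $(y,y,y^{-2})$, for a $u$-cycle $y$, and mark everything. Its cost is at most $u/2+2$. In case 2 take $(1^u\mid u^*\mid u^*)$, of cost $1$.

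In case 3 the prime number theorem for arithmetic progressions gives a prime $p=n-s-jL$ with $3\le j=o(n)$. Use $S$ and $j$ copies of $P$.
\end{proof}

Let $\lambda_i$ be the type of an extremal element of $\cA_i$. When $h=0$ these form a datum of genus $g$, with $g\ge1$ in the exact setting. If $r$ is bounded we take it constant, and then $\sum w_i\le r-2$. In each of the following cases we find the required homomorphism, which is a contradiction.

\medskip
\noindent(1). \emph{The case $h>0$.}

If no generators $x_i$ remain, then $h\ge2$ and $\Gamma$ maps onto a free group of rank two. Otherwise merge all the $\lambda_i$ into one type $\rho$, of index at least $(1/2-o(1))n$. Let $\alpha$ be $(n-2,2)$ for $n$ even and $(n-2,1,1)$ for $n$ odd. This type is a single conjugacy class of $A_n$. By Lemma \ref{use}(1), $(\alpha,\alpha,\rho)$ is full. The product of the first two permutations is a commutator $[y,z]$ in $A_n$, where $\langle y,z\rangle$ contains them both. Send one pair of hyperbolic generators to $y,z$ and the others to $1$.

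From now on $h=0$, so $r\ge3$ by \eqref{hyp}.

\medskip
\noindent(2). \emph{The case $r\ge5$, or $r\le4$ and $\sum w_i<r-2$.}

If $r\ge5$, merge $\lambda_1$ with $\lambda_2$, merge $\lambda_3$ with $\lambda_4$, and merge all the rest. The sum of the indices is then at least $(5/2-o(1))n$. If $r=4$, order the generators so that $w_3+w_4<1$, and merge the first two. In these cases, and also when $r=3$, Lemma \ref{use}(1) applies.

\medskip
\noindent(3). \emph{The case $r=4$ and $\sum w_i=2$.}

All the weights are $1/2$. So each generator is pure of base $2$, or has type $(d,1^{n-d})$ for a prime $d>n/2$ with $d=(1/2+o(1))n$. By \eqref{hyp} we may suppose that $\lambda_1$ is of the second kind. By (J) it is enough to realize the datum.

Suppose that one of the other three types has a fixed point. Let $\lambda_4$ have the largest index among those that do, and merge $\lambda_2$ with $\lambda_3$. We claim that the result is a datum. This is clear if $v_2+v_3\le n-1$. Otherwise, as the sum of the indices is even, it suffices that $v_1+v_4\ge n-1$. For $n$ even, $v_1\ge n/2$ and $v_4\ge n/2-1$. For $n$ odd, all the types have fixed points, so $v_4\ge n/2$, while $v_1\ge(n-1)/2$. The claim follows. Now use Lemma \ref{use}(2) if the new genus is positive, and (B) if it is zero.

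If the other three types are all $(2^{n/2})$, merge two of them. The sum of the indices is at least $2n-2+(d-1-n/2)$. So Lemma \ref{use}(2) applies unless $n=2d-2$. In that event $d$ is the largest prime occurring in $\cA_1$, by extremality, and all such primes exceed $n/2$. So the reduced periods are $(2,2,2,d)$ and all the signs are $+1$. This is an excluded case.

\medskip
\noindent(4). \emph{The case $r=3$, $\sum w_i=1$, with a generator of base $1$.}

Let this generator be the first. By Lemma \ref{use}(2) we may assume $g=0$, so we are not in the exact setting. Take $w_2\ge w_3$. Then $w_2\ge1/4$, so the second generator has base $k\le4$.

Each part $s$ of $\lambda_2$ or $\lambda_3$ gives a piece $C_s$ of cost $0$, namely $(1^s\mid s\mid s^*)$ or $(1^s\mid s^*\mid s)$. We apply Lemma \ref{use}(3) with $P=C_k$. If $\gcd(n,k)=1$, take $S$ empty.

Otherwise $k$ is a power of a prime $q\in\{2,3\}$ that divides $n$. As (a) fails, we can choose the extremal types so that $\lambda_2$ or $\lambda_3$ has a part $s$ prime to $q$. Make the choice with $s$ least. If $\lim s/n<w_1$, take $S=\{C_s\}$. So assume that $\lim s/n\ge w_1>0$.

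If $\lambda_1$ has only one long cycle, its length is a prime between $n/2$ and $n-3$. As $\gcd(k,s)=1$, we finish by (B) and (J).

If not, then $w_1\le1/3$, so $w_2\ge1/3$ and $w_3\ge1/6$. The type containing $s$ has a second part prime to $q$, because $q\mid n$. So it belongs to a mixed generator with $x\le1/3$. Its base is divisible by $q$, by the minimality of $s$. Its weight is therefore at most $1/6$, and equality forces base $2$ and $x=1/3$. Lemma \ref{double} now provides an extremal type with a fixed point, contrary to the minimality of $s$.

\medskip
It remains to treat $r=3$ and $\sum w_i=1$ with no generator of base $1$. By \eqref{hyp} the generators are not all pure, and at most one is pure of base $2$. A generator that is not pure has weight at most $1/4$. So we may take the first to be pure of base $2$, and the second not pure. Then $(w_2,w_3)$ is $(1/4,1/4)$ or $(1/6,1/3)$, and Lemma \ref{shape} leaves the three cases below.

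Write $f_i$ for the number of fixed points of $\lambda_i$. \emph{If $g\ge1$, we first replace two transpositions of $\lambda_1$ by four fixed points.} This gives a datum of genus $g-1$, with types still in the $\cA_i$ and with $f_1\ge4$. Thus $f_1\le3$ will imply that there is equality in \eqref{RH} and that we are not in the exact setting.

We apply Lemma \ref{use}(3), making $S$ from the following covers of genus $0$:
\[
Q_1=(1\mid1\mid1),\qquad Q_2=(1,1\mid2\mid2),\qquad Q_3=(2,1\mid2,1\mid3),\qquad Q_4=(2,2\mid3,1\mid3,1).
\]
They come from the natural actions of $S_1,S_2,S_3$ and $A_4$. We may permute the fibres of each, and mark one of its parts, at no cost.

\medskip
\noindent(5). \emph{The second generator has base $2$ and $x=1/2$. The third is of the same kind, or is pure of base $4$.}

Let $k\in\{2,4\}$ be the third base, and take the regular dihedral cover $P=(2^k\mid2^k\mid k,k)$. If $n$ is odd, take $S$ empty.

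Let $n$ be even. A mixed type here has a single long cycle, of odd length, and so has a fixed point. If $\lambda_1$ or $\lambda_3$ can be chosen with a fixed point as well, take $S=\{Q_1\}$. If not, their cycle lengths are always even and $f_1=0$. This is exception (a).

\medskip
\noindent(6). \emph{The second generator has base $2$ and $x=1/3$. The third is pure of base $3$.}

Take $P=(2^3\mid2^3\mid3^2)$, of degree $6$, and put $f=f_1+f_2$. If $g=0$, choose $\lambda_2$ with as many odd cycles as possible and, by Lemma \ref{double}, with one long cycle. Then $\lambda_1$ and $\lambda_2$ have $f$ or $f+1$ odd cycles between them, and this number is even. So $f=0$ is exception (a), and $f\le2$ with $3\mid n$ is exception (b). For every $g$ we may therefore assume that $f\ge1$, and that $f\ge3$ if $3\mid n$.
\begin{itemize}
\item If $\gcd(n,6)=1$, take $S$ empty.
\item If $\gcd(n,6)=2$, take $Q_3$ with one of its fixed points marked.
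\item If $\gcd(n,6)=3$, then $f_1\ge2$ or $f_2\ge2$. Take $Q_2$ in the form $(1,1\mid2\mid2^*)$ or $(2\mid1,1\mid2^*)$.
\item If $6\mid n$ and $f_1,f_2\ge1$, take $Q_1$. If $6\mid n$ and one of $f_1,f_2$ is zero, the other is at least $3$. Take $Q_2$ and $Q_3$ as above, of total degree $5$.
\end{itemize}

\medskip
\noindent(7). \emph{The second generator has base $3$ and $x=1/2$. The third is pure of base $3$.}

Take the regular tetrahedral cover $P=(2^6\mid3^4\mid3^4)$. The type $\lambda_2$ has one long cycle, of prime length $d$. As $3\nmid d$, we have $f_2+f_3\ge1$.

If $n$ is odd, take $S$ empty when $3\nmid n$. When $3\mid n$, take $Q_4$ with one of its fixed points marked.

If $n$ is even and $f_1\ge1$, take $Q_1$ when $3\mid n$. When $3\nmid n$, take $Q_3$ in the form $(2,1\mid2^*,1\mid3)$ or $(2,1\mid3\mid2^*,1)$.

Finally let $f_1=0$, so that $n$ is even and $g=0$. Every long prime in $\cA_2$ exceeds $n/2$, since otherwise two such cycles would make the generator thin. We have $f_2,f_3\le2$, and $\lambda_2$ has $1+(n-d+2f_2)/3$ cycles. This integer cannot increase when $d$ is replaced by a larger odd prime, so we may take $d$ to be the largest long prime. The equation $g=0$ reads
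\[
2d-n=4(f_2+f_3)-6 .
\]
Hence $f_2+f_3\ge2$. If equality holds, then $n=2d-2$ and $d$ is the only long prime, which is exception (c). Otherwise both $f_2$ and $f_3$ are positive, and one of them is $2$. Then both $\{Q_1\}$ and $\{Q_1,Q_4\}$ are available at cost $0$. One of $n-1$ and $n-5$ is prime to $6$, so one of the two serves as $S$.

\medskip
The cases are exhausted, and Theorems \ref{main} and \ref{smooth} are proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The reduced periods are the $m_i$, so \eqref{hyp} holds and (c) does not. In (b) the third type would have at most two cycles, making \eqref{RH} strict. In (a) the periods must be $(3,3,d)$, with $3\mid n$ and $j(d-1)=2n/3-2$, where $j=\lfloor n/d\rfloor$. As $n\le(j+1)d-1$, this gives $d(j-2)\le3j-8$. So $j=1$ and $n=3(d+1)/2$.

(2) Use as many $m_i$-cycles as possible, subject to their number being even. This number is positive, so the reduced periods are the $m_i$. Also $v_i>(n/m_i-2)(m_i-1)$. Hence $\sum v_i>2n+n\mu-2\sum m_i\ge2n$, and Theorem \ref{smooth} applies.
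\end{proof}

\begin{thebibliography}{99}
\bibitem{Berkovich} V. G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993), 5--161.
\bibitem{Boccara} G. Boccara, Cycles comme produit de deux permutations de classes donn\'ees, \emph{Discrete Math.} 38 (1982), 129--142.
\bibitem{BT} U. Brezner and M. Temkin, Lifting problem for minimally wild covers of Berkovich curves, \emph{J. Algebraic Geom.} 29 (2020); arXiv:1709.10416.
\bibitem{Conder80} M. D. E. Conder, Generators for alternating and symmetric groups, \emph{J. London Math. Soc.} 22 (1980), 75--86.
\bibitem{Conder81} M. D. E. Conder, More on generators for alternating and symmetric groups, \emph{Quart. J. Math. Oxford} 32 (1981), 137--163.
\bibitem{EKS} A. L. Edmonds, R. S. Kulkarni and R. E. Stong, Realizability of branched coverings of surfaces, \emph{Trans. Amer. Math. Soc.} 282 (1984), 773--790.
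\bibitem{Everitt} B. Everitt, Alternating quotients of Fuchsian groups, \emph{J. Algebra} 223 (2000), 457--476.
\bibitem{FvdP} J. Fresnel and M. van der Put, \emph{Rigid Analytic Geometry and its Applications}, Birkh\"auser, 2004.
\bibitem{Henrio} Y. Henrio, Arbres de Hurwitz et automorphismes d'ordre $p$ des disques et des couronnes $p$-adiques formels, arXiv:math/0011098.
\bibitem{LS} M. W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, \emph{J. Algebra} 276 (2004), 552--601.
\bibitem{Miller} G. A. Miller, On the groups generated by two operators, \emph{Bull. Amer. Math. Soc.} 7 (1901), 424--426.
\bibitem{SWZ} J. Song, H. Wen and Z. Zhang, The Hurwitz existence problem in prime degree, arXiv:2609.20572.
\bibitem{Wewers} S. Wewers, Three point covers with bad reduction, \emph{J. Amer. Math. Soc.} 16 (2003), 991--1032.
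\bibitem{Wielandt} H. Wielandt, \emph{Finite Permutation Groups}, Academic Press, 1964.
\bibitem{Zannier} U. Zannier, On Davenport's bound for the degree of $f^3-g^2$ and Riemann's existence theorem, \emph{Acta Arith.} 71 (1995), 107--137.
\bibitem{linear} Article on a linear bound for the alternating quotients of the triangle groups $\Delta(3,q,r)$, \emph{Comm. Algebra}, doi:10.1081/AGB-200027762.
\end{thebibliography}

\end{document}
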